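\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\hil}{\mathcal{H}}
\newcommand{\mfh}{\mathfrak{h}}
\newcommand{\Qf}{\mathcal{Q}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\Hp}{H_{\mathrm{ph}}}
\newcommand{\Pp}{P_{\mathrm{ph}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\half}{\tfrac12}

\title{The Bloch--Nordsieck law in non-relativistic QED\\ at arbitrary coupling}
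\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Perturbative quantum electrodynamics predicts that the probability of radiating less energy than $\eps$ vanishes like $\eps^{\ga}$, with an explicit exponent $\ga$. We prove this law for the translation invariant Pauli--Fierz model with spin and for the massless Nelson model. The result holds without an infrared cut-off, at every coupling, and for almost every total momentum in the low energy range. In particular, we determine the exact infraparticle singularity of the electron propagator in the Nelson model. The proof uses an energy window and a family of soft-photon detectors in place of scattering states.
\end{abstract}

\section{Introduction}

An electron which changes its velocity from $v'$ to $v$ emits infinitely many photons \cite{BN37}. What can be measured is the inclusive probability that the radiated energy stays below the resolution $\eps$ of the apparatus. Summation of the infrared logarithms of perturbation theory \cite{Sch49,YFS61,We65} gives
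\begin{equation}\label{BN}
\mathrm{Pr}(\eps)\sim Z\eps^{\ga},\qquad
\ga=\frac{\alpha}{4\pi^2}\int_{S^2}dn\,\Big|\frac{v_\perp}{1-n\cdot v}-\frac{v'_\perp}{1-n\cdot v'}\Big|^2
\end{equation}
as $\eps\to0$, where $\perp$ denotes the component orthogonal to $n$. We call (\ref{BN}) the Bloch--Nordsieck law. The same mechanism is expected to turn the pole of the electron propagator into a branch point with a computable exponent. This is the singularity by which an infraparticle is recognized \cite{Sc63,Ki68}.

Outside perturbation theory such power laws are known in solvable models, in which the recoil of the electron is neglected \cite{BN37,De03}. For models with recoil the qualitative picture is well established. The Hamiltonian $H(P)$ at total momentum $P$ has no ground state in Fock space \cite{Fr73,HH08,Da20}. A ground state reappears when a cloud of soft photons is split off. This was shown for weak coupling in \cite{Pi03,CF07}, and for the Pauli--Fierz model at arbitrary coupling and almost all small momenta in \cite{HS}. Logarithmic bounds on the size of the cloud are given in \cite{CF07}, and the spectrum above the threshold is studied in \cite{CFFS12}. These results show that the spectral weight within distance $\eps$ of the threshold tends to zero. To our knowledge, its exact rate of decay has not been established in these models for any non-zero coupling.

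In the present paper we solve this problem. Our description of inclusive events by an energy window follows a proposal of Dybalski \cite{Dy12}, which adapts the particle detectors of \cite{AH67,BPS91} to the Nelson model. There an inclusive event is described, without reference to scattering states, by particle counters in coincidence with a spectral projection of the Hamiltonian. Photons above the width of the energy window are counted, and the window controls the others. The width is fixed in \cite{Dy12}, and the projections are constructed with an infrared cut-off. We let the window shrink, and the weights in our proof can be read as counters whose threshold is lowered along with it.

We consider the Hamiltonians
\begin{equation}\label{Ham}
H(P)=\half\big(P-\Pp-\phi(G)\big)^2+\Hp+\phi(g)+\tau\cdot\phi(B),
\end{equation}
where $\tau$ is the vector of Pauli matrices and the bare mass is one. Let $\hat\rho\in C_0^\infty(\R^3)$ be real. The Pauli--Fierz model is given by
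\[
G(k)=\sqrt{4\pi\alpha}\,(2\pi)^{-3/2}\frac{\hat\rho(k)}{\sqrt{2|k|}}\,\epsilon(k),\qquad B=\tfrac i2\,k\wedge G,\qquad g=0,
\]
where $\hat\rho(0)=1$ and $\epsilon(k)$ are real polarization vectors. The Nelson model is given by $G=B=0$ and $g=\lambda\hat\rho/\sqrt{2|k|}$. Let $E(P)$ be the bottom of the spectrum of $H(P)$. The inclusive event of interest is the projection
\[
Q(\eps)=\one_{[0,\eps]}\big(H(P)-E(P)\big).
\]
Our main result, Theorem~\ref{main}, holds for all $\alpha$ and $\lambda$, and for almost every $P$ with $E(P)<\inf E+\half$. It says that the limit
\begin{equation}\label{law}
Z(\psi)=\lim_{\eps\to0}\eps^{-\ga}\|Q(\eps)\psi\|^2
\end{equation}
exists for all $\psi$ in an explicit dense subspace, and is strictly positive except on a proper subspace. With $v=\nabla E(P)$, the exponents in the two models are
\begin{equation}\label{exponents}
\ga_{\mathrm{PF}}=\frac{\alpha}{\pi}\Big(\frac1{|v|}\log\frac{1+|v|}{1-|v|}-2\Big),\qquad
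\ga_{\mathrm{N}}=\frac{2\pi\lambda^2\hat\rho(0)^2}{1-|v|^2}.
\end{equation}
Thus all corrections of higher order are contained in the renormalized velocity. In the Nelson model we obtain for the Fock vacuum $\Omega$
\[
\lan\Omega,\e^{-tH(P)}\Omega\ran\sim \mathrm{const}\cdot t^{-\ga_{\mathrm N}}\,\e^{-tE(P)},\qquad t\to\infty,
\]
with a non-zero constant (Corollary~\ref{Nelson}). The theorem also holds in the coherent representations of the field. It therefore applies to a dressed electron which receives a sudden momentum transfer, and gives the exponent (\ref{BN}) whenever that exponent is smaller than one (Corollary~\ref{kick}).

Let us outline the proof. The quantity to be computed is polynomially small, so approximations of $\e^{-tH(P)}\psi$ in norm are of no use. We factor out of this vector the operator describing the silence of a photon counter of efficiency $\e^{-t(|k|-v\cdot k)}$, together with a coherent state. This is a time dependent exponential weight in the spirit of Agmon. For this particular efficiency the power law splits off as an explicit scalar. The remaining vector evolves with the dressed Hamiltonian, to which the counter adds a photon mass of order $1/t$. The recoil terms are small relative to this massive operator. The reason is that a lower bound on the curvature of $E$ controls the fluctuations of the electron's velocity, and such a bound holds almost everywhere by concavity. The use of concavity at this point is taken from \cite{HS}.

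In Section~\ref{Prelim} we define the models and collect their elementary properties. Section~\ref{Detectors} introduces the detectors and states three propositions, whose proofs are given in the Appendices. Section~\ref{Inclusive} contains the main theorem and its consequences. In Section~\ref{Outlook} we discuss the limitations of the result.

\section{Preliminaries}\label{Prelim}

Let $\mfh$ be the space of square-integrable functions of $k\in\R^3$ and of a polarization index with finitely many values. We suppress this index; integrals over $k$ and over $S^2$ include a sum over it. We work on $\hil=\mathbb C^2\otimes\Gamma(\mfh)$ and set $\Hp=\dG(|k|)$, $\Pp=\dG(k)$, $N=\dG(1)$ and $\phi(h)=a^*(h)+a(h)$. For real $h\in\mfh$ the Weyl operator $W(h)=\e^{a^*(h)-a(h)}$ satisfies $W(h)a(k)W(h)^*=a(k)-h(k)$. We often use the standard bounds
\begin{equation}\label{standard}
\|a(h)\psi\|\le\|w^{-1/2}h\|\,\|\dG(w)^{1/2}\psi\|,\qquad \|a^*(h)\psi\|^2=\|a(h)\psi\|^2+\|h\|^2\|\psi\|^2,
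\end{equation}
where $w\geq 0$ is a function of $k$ which is positive on the support of $h$.

The form factors $G=(G_1,G_2,G_3)$ and $g$ are real, $B=(B_1,B_2,B_3)$ is purely imaginary, and all of them vanish for $|k|>\Lambda$. We assume that, with $\hat k=k/|k|$ and bounded $G^0,g^0$,
\[
G=|k|^{-1/2}\big(G^0(\hat k)+O(|k|)\big),\qquad g=|k|^{-1/2}\big(g^0(\hat k)+O(|k|)\big),\qquad B=O(|k|^{1/2}).
\]
No smallness is required. A \emph{cloud} is a real function $c$, vanishing for $|k|>\Lambda$, such that
\begin{equation}\label{cloud}
c(k)=|k|^{-3/2}\big(c^0(\hat k)+O(|k|)\big)
\end{equation}
with bounded $c^0$. The substitution $a\to a-c$ in (\ref{Ham}) gives the Hamiltonian in the coherent representation defined by $c$:
\begin{align*}
H^c(P)&=\half\,p^c(P)^2+\Hp+\phi(g-|k|c)+\tau\cdot\phi(B)+\int dk\,(|k|c^2-2gc),\\
p^c(P)&=P-\Pp-\phi(G-kc)+\int dk\,(2Gc-kc^2).
\end{align*}
We understand $H^c(P)$ as a quadratic form on $\Qf=D(\Hp^{1/2})\cap D(|\Pp|)$, so that $H^0(P)=H(P)$. We also set $\Qf_1=\Qf\cap D(N^{1/2})$. Expressions like $\lan\xi,H^c(P)\chi\ran$ are meant in the sense of forms.

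\begin{lemma}\label{forms}
The form $H^c(P)$ is closed and satisfies $H^c(P)\ge\half p^c(P)^2+\half\Hp-C$ with $C$ independent of $P$. The bottom of its spectrum is $E(P)$, for every cloud $c$.
\end{lemma}
\begin{proof}
By (\ref{standard}), all the field operators above are bounded relative to $\Hp^{1/2}$. This gives the inequality and shows that the form norm is equivalent to that of $\Pp^2+\Hp+1$. For $c_\si=c\one_{\{|k|>\si\}}$ we have $H^{c_\si}(P)=W(c_\si)H(P)W(c_\si)^*$. By (\ref{standard}), $H^c(P)-H^{c_\si}(P)$ is of order $\si^{1/2}$ as a bounded form on $\Qf$. Now let $\si\to0$.
\end{proof}

In particular $E_0:=\inf_PE(P)$ is finite. Since
\begin{equation}\label{shift}
H^c(P+q)=H^c(P)+q\cdot p^c(P)+\half q^2,
\end{equation}
the function $E(P)-\half P^2$ is concave. The next lemma is a variant of a well known consequence of this fact, cf.\ \cite{LMS07}.

\begin{lemma}\label{concave}
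Let $\mathsf E\ge E_0$ be a function on $\R^3$ such that $\mathsf E(P)-\half P^2$ is concave, and set $b(P)=\sqrt{2(\mathsf E(P)-E_0)}$. Then $\mathsf E(P)-\mathsf E(P-k)\le b(P)|k|$ for all $P$ and $k$.
\end{lemma}
\begin{proof}
By concavity there is $v$ such that $\mathsf E(P+q)\le\mathsf E(P)+v\cdot q+\half q^2$ for all $q$. Taking $q=-v$ we get $|v|\le b(P)$, and hence $b(P+q)\le b(P)+|q|$. Finally, $\half(b(P)^2-b(P-k)^2)\le b(P)(b(P)-b(P-k))$.
\end{proof}

\begin{definition}\label{regular}
Let $L\ge1$. A momentum $P$ is \emph{$L$-regular} if $\sqrt{2(E(P)-E_0)}\le1-1/L$ and there is $v\in\R^3$ such that
\begin{equation}\label{curv}
E(P+q)\ge E(P)+v\cdot q-Lq^2\qquad\text{for all }q\in\R^3.
\end{equation}
It is \emph{regular} if it is $L$-regular for some $L$.
\end{definition}

If $P$ is $L$-regular, then $v=\nabla E(P)$ by concavity, and $|v|\le1-1/L$ by Lemma~\ref{concave}. As $E$ is bounded from below, it suffices to check (\ref{curv}) for small $q$, at the price of a larger $L$. By Alexandrov's theorem, a concave function has a second order Taylor expansion almost everywhere \cite{EG}. Hence \emph{almost every point of the non-empty open set $\{E<E_0+\half\}$ is regular}. So is every minimizer of $E$, and every point of this set near which $E$ is of class $C^2$. The last case covers all small momenta at weak coupling, under the assumptions of \cite{FP10,AH12}.

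From now on $P$ is $L$-regular and $c$ is a cloud. We write $X\les Y$ if $X\le CY$ with a constant depending only on the form factors, on $L$, and on the bounds in (\ref{cloud}). We set
\[
\om(k)=|k|-v\cdot k,\qquad c_v=\frac{g-v\cdot G}{\om},\qquad K=K(P)=H^{c_v}(P)-E(P).
\]
Then $|k|/L\le\om\le2|k|$, the function $c_v$ is a cloud, and $K\ge0$. The operator $D=p^{c_v}(P)-v$ describes the fluctuations of the electron's velocity.

\begin{lemma}\label{normal}
Let $F=G-kc_v$, so that $|F|\les|k|^{-1/2}$. Then
\begin{equation}\label{K}
K=\half D^2+\dG(\om)+\tau\cdot\phi(B)+\mathrm{const},\qquad D=\mathrm{const}-\Pp-\phi(F).
\end{equation}
Moreover, $\pm q\cdot D\le K+(L+\half)q^2$ for all $q\in\R^3$, and for $\xi,\chi\in\Qf$, $\ka>0$,
\begin{align}
\|D_i\xi\|&\les\|(K+1)^{1/2}\xi\|,\label{Dhigh}\\
|\lan\xi,D_i\chi\ran|&\les\ka^{-1/2}\|(K+\ka)^{1/2}\xi\|\,\|(K+\ka)^{1/2}\chi\|.\label{Dlow}
\end{align}
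\end{lemma}
\begin{proof}
Write $\half(p^{c_v})^2=\half D^2+v\cdot D+\half v^2$. The fields in $v\cdot D$ and $\phi(g-|k|c_v)$ add up to $\phi(g-v\cdot G-\om c_v)=0$, which gives (\ref{K}). By (\ref{shift}), Lemma~\ref{forms} and (\ref{curv}), we have $K+q\cdot D+\half q^2\ge-Lq^2$. With $|q|=\ka^{1/2}$ this yields $\pm D_i\les\ka^{-1/2}(K+\ka)$, and hence (\ref{Dlow}). The bound (\ref{Dhigh}) follows from Lemma~\ref{forms}.
\end{proof}

Finally we introduce the mismatch between the electron's cloud and the cloud of the representation, and the associated exponent:
\begin{equation}\label{gamma}
f=c_v-c,\qquad \ga=\int_{S^2}dn\,|f^0(n)|^2,\qquad f^0(n)=\frac{g^0(n)-v\cdot G^0(n)}{1-v\cdot n}-c^0(n).
\end{equation}
For $c=0$ an elementary integration gives (\ref{exponents}). For $c=c_{v'}$ in the Pauli--Fierz model we get the exponent in (\ref{BN}). We abbreviate $\hat H=H^c(P)-E(P)$. This operator is obtained from (\ref{K}) by the substitution $a\to a+f$.

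\section{Soft-photon detectors}\label{Detectors}

The projection $\Pi_\si=\Gamma(\one_{\{|k|>\si\}})$ corresponds to the event that an ideal counter finds no photon of energy at most $\si$. It satisfies $1-\Pi_\si\le\dG(\one_{\{|k|\le\si\}})$. The first proposition shows that such a counter rarely responds to a dressed electron, that is, to a vector in $\ker K$. Existence of dressed electrons is known in the cases treated in \cite{Pi03,CF07,HS}. We need uniform bounds and the general model (\ref{Ham}), so we give a proof in Appendix~\ref{AppA}.

\begin{proposition}\label{dressed}
(a) The space $\ker K$ is non-zero and finite dimensional. Each unit vector $\xi\in\ker K$ satisfies
\begin{equation}\label{softbound}
\|a(k)\xi\|\les|k|^{-1},\qquad \|(1-\Pi_\si)\xi\|^2\les\si,
\end{equation}
and $a(k)\xi=0$ for almost all $k$ with $F(k)=B(k)=0$.

(b) Let $P_j\to P$ be $L$-regular and let $\xi_j\in\ker K(P_j)$ be unit vectors. Then $\nabla E(P_j)\to v$, and a subsequence of $(\xi_j)$ converges in norm to an element of $\ker K(P)$.
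\end{proposition}

Next we define a counter whose threshold decreases with time. Fix $0<\si\le1$ and put $s=1/\si$. For $t\ge s$ let
\[
u_t=\one_{\{|k|\le\si\}}\,\e^{-t\om},\qquad m_t=(1-u_t)^{1/2},\qquad \nu_t=\frac{\partial_tm_t}{m_t}=\frac{\om u_t}{2m_t^2},\qquad N_t=\dG(\nu_t).
\]
We often omit the index $t$ of these functions. If each photon is registered with probability $u_t(k)$, then the probability of no response in the state $\psi$ is $\|\Gamma(m_t)\psi\|^2$. On the ball $|k|\le\si$ we have
\begin{equation}\label{mnu}
t\om u\le m^2\le t\om,\qquad \nu=\frac{\om}{2(\e^{t\om}-1)}\le\frac1{2t}.
\end{equation}
Hence $mf\in\mfh$, and $\nu_t$ tends to $1/(2t)$ as $k\to0$. We define a contraction $Y_t$ and a number $\vartheta_t$ by
\[
Y_t=\Gamma(m_t)W(m_tf)^*,\qquad \vartheta_t=\exp\Big(-\half\int dk\,(u_s-u_t)f^2\Big).
\]

The power law is contained in $\vartheta_t$. For $\theta=1-v\cdot n\in[1/L,2]$, Frullani's formula gives
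\[
\int_0^\si\frac{dr}r\big(\e^{-s\theta r}-\e^{-t\theta r}\big)=\log(\si t)-\int_1^\infty\frac{dx}x\big(\e^{-\theta x}-\e^{-\si t\theta x}\big).
\]
The last integral is bounded and converges as $t\to\infty$. The same is true of the contribution of the term $O(|k|)$ in (\ref{cloud}) to $\log\vartheta_t$. Therefore
\begin{equation}\label{theta}
1\les(\si t)^\ga\vartheta_t^2\les1,\qquad\text{and}\qquad\lim_{t\to\infty}t^\ga\vartheta_t^2\ \text{ exists.}
\end{equation}

Conjugation by $Y_t$ produces the operators
\begin{align*}
\delta_t&=a^*\big(kuf/m+(m^{-1}-1)F\big)+a\big((m-1)F\big)+\int dk\,Fuf,\\
\beta_t&=a^*\big((m^{-1}-1)B\big)+a\big((m-1)B\big)+\int dk\,\bar Buf.
\end{align*}
Each of them has three components. We collect them in the following form on $\Qf_1$:
\begin{equation}\label{R}
\lan\xi,R_t\chi\ran=-\half\lan D\xi,\delta_t\chi\ran-\half\lan\delta_t^*\xi,D\chi\ran+\half\lan\delta_t^*\xi,\delta_t\chi\ran+\lan\xi,\tau\cdot\beta_t\chi\ran,
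\end{equation}
where the sum over the components is understood. We measure $R_t$ in the norm
\[
\|\xi\|_t^2=\lan\xi,(K+N_t+t^{-1})\xi\ran,
\]
which is equivalent to the norm of $\Qf_1$, locally uniformly in $t$. Estimates based on (\ref{standard}) and (\ref{Dhigh}) alone show only that $R_t$ is bounded in this norm. The following improvement is the main technical step. It is proven in Appendix~\ref{AppB}.

\begin{proposition}\label{recoil}
For $t\ge s$ and $\xi,\chi\in\Qf_1$ we have $|\lan\xi,R_t\chi\ran|\les t^{-1/4}\|\xi\|_t\|\chi\|_t$.
\end{proposition}

We fix $\si_0\in(0,1]$ so small that the constant in this bound, multiplied by $\si_0^{1/4}$, is at most $\half$. The third proposition, proven in Appendix~\ref{AppC}, expresses the semigroup in terms of the detectors.

\begin{proposition}\label{evolution}
Let $\si\le\si_0$ and $\psi\in\Pi_\si\hil$. There is a continuous function $t\mapsto\chi_t\in\hil$ on $[s,\infty)$, locally square integrable with values in $\Qf_1$, such that
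\begin{equation}\label{chi}
\partial_t\chi_t=-(K+N_t+R_t)\chi_t,\qquad\chi_s=W(m_sf)\psi.
\end{equation}
The equation holds in the dual of $\Qf_1$, and $\|\chi_t\|^2$ is locally absolutely continuous with derivative $-2\,\mathrm{Re}\lan\chi_t,(K+N_t+R_t)\chi_t\ran$. Moreover,
\begin{equation}\label{factor}
\e^{-(t-s)\hat H}\psi=\vartheta_t\,Y_t\chi_t.
\end{equation}
\end{proposition}

It remains to see how $Y_t$ acts on vectors which do not trigger the counter $N_t$.

\begin{lemma}\label{silent}
Let $t_j\to\infty$ and let $\chi_j\in\Qf_1$ be bounded in $\hil$, with $t_j\lan\chi_j,N_{t_j}\chi_j\ran\to0$. Then $\|Y_{t_j}\chi_j\|^2-2^{-\ga}\|\chi_j\|^2\to0$.
\end{lemma}
\begin{proof}
Fix $\ell\ge1$ and let $t=t_j\ge\ell s$. For $|k|\le\ell/t$ the function $t\nu_t$ is bounded from below by a positive constant depending on $\ell$. So we may replace $\chi_j$ by $\Pi_{\ell/t}\chi_j$, and this does not increase the expectation value of $N_t$. We write $Y_t=Y^<\otimes Y^>$, according to whether $|k|\le\ell/t$ or not. The first factor acts on the vacuum, and
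\[
\|Y^<\Omega\|^2=\exp\Big(-\int_{|k|\le\ell/t}dk\,u(1-u)f^2\Big).
\]
As $j\to\infty$ and then $\ell\to\infty$, this tends to $\e^{-\ga\log2}$ by Frullani's formula. Set $u^>=u\one_{\{|k|>\ell/t\}}$. Since $1-\Gamma(1-u^>)\le\dG(u^>)$, we have
\[
0\le1-(Y^>)^*Y^>\le2\,\dG(u^>)+2\int dk\,u^>f^2\les tN_t+\int_\ell^\infty\frac{dx}x\,\e^{-x/L},
\]
where we used $u^>\le2Lt\nu_t$. The expectation value of the right hand side vanishes in the same double limit.
\end{proof}

\section{Inclusive probabilities}\label{Inclusive}

We now combine the detectors with the energy window $Q(\eps)=\one_{[0,\eps]}(\hat H)$. Let $\mathcal D_\ga$ be the space of all $\psi\in\hil$ such that
\[
\|(1-\Pi_\si)\psi\|^2=O(\si^{\ga'})\quad\text{as }\si\to0,\quad\text{for some }\ga'>\ga.
\]
It is dense, since it contains $\Pi_\si\hil$ for every $\si>0$. We denote Euler's Gamma function by $\Gamma_{\rm E}$.

\begin{theorem}\label{main}
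Let $P$ be regular, let $c$ be a cloud, and let $\ga$ be given by (\ref{gamma}).
\begin{enumerate}
\item[(a)] For $\eps>0$ and $0<\si\le\si_0$ we have $\|Q(\eps)\Pi_\si\|^2\les(\eps/\si)^\ga$.
\item[(b)] For every $\psi\in\mathcal D_\ga$ the following limits exist and are finite:
\[
Z(\psi):=\lim_{\eps\to0}\eps^{-\ga}\|Q(\eps)\psi\|^2=\frac1{\Gamma_{\rm E}(1+\ga)}\lim_{t\to\infty}t^\ga\lan\psi,\e^{-t\hat H}\psi\ran.
\]
\item[(c)] For all sufficiently small $\si$, the quadratic form $Z$ is bounded on $\Pi_\si\hil$ and strictly positive outside a proper closed subspace of $\Pi_\si\hil$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\si\le\si_0$ and $\psi\in\Pi_\si\hil$. Take $\chi_t$ from Proposition~\ref{evolution} and set $y(t)=\lan\chi_t,(K+N_t)\chi_t\ran\ge0$. By Proposition~\ref{recoil} and the choice of $\si_0$,
\[
\frac d{dt}\|\chi_t\|^2\le-y(t)+Ct^{-5/4}\|\chi_t\|^2.
\]
Since $\|\chi_s\|=\|\psi\|$ and $t^{-5/4}$ is integrable, it follows that
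\begin{equation}\label{energy}
\|\chi_t\|\les\|\psi\|,\qquad\int_s^\infty dt\,y(t)\les\|\psi\|^2,\qquad \text{and}\quad A:=\lim_{t\to\infty}\|\chi_t\|\ \text{ exists.}
\end{equation}
By (\ref{factor}) and (\ref{theta}), $\|\e^{-T\hat H}\psi\|^2\les(1+\si T)^{-\ga}\|\psi\|^2$ for $T\ge0$. As $\|Q(\eps)\psi\|\le\e\,\|\e^{-\hat H/\eps}\psi\|$, this proves (a).

To prove (b), we first find $t_j\uparrow\infty$ such that $t_{j+1}/t_j\to1$ and $t_jy(t_j)\to0$. Let $\eta(T)=T^{-1}+\int_T^\infty y$, and define $T_0=s$ and $\log(T_{j+1}/T_j)=\eta(T_j)^{1/2}$. Then $T_j\to\infty$, and each interval $(T_j,T_{j+1})$ contains a point $t_j$ with $\chi_{t_j}\in\Qf_1$ and $t_jy(t_j)\le\eta(T_j)^{1/2}$. Lemma~\ref{silent} and (\ref{factor}) give
\[
\lim_{j\to\infty}(2t_j)^\ga\lan\psi,\e^{-2(t_j-s)\hat H}\psi\ran=A^2\lim_{t\to\infty}t^\ga\vartheta_t^2.
\]
The function $t\mapsto\lan\psi,\e^{-t\hat H}\psi\ran$ is monotone and $t_{j+1}/t_j\to1$. Hence $t^\ga\lan\psi,\e^{-t\hat H}\psi\ran$ converges to the same number as $t\to\infty$.

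By Karamata's theorem \cite[Section XIII.5]{Fe}, a finite measure $M$ on $[0,\infty)$ satisfies $\eps^{-\ga}M([0,\eps])\to Z$ as $\eps\to0$ if and only if $t^\ga\int\e^{-tx}dM(x)\to\Gamma_{\rm E}(1+\ga)Z$ as $t\to\infty$. This proves (b) for $\psi\in\Pi_\si\hil$. In view of (\ref{theta}) it also shows that
\begin{equation}\label{ZA}
\si^{-\ga}A^2\les Z(\psi).
\end{equation}

For a general $\psi\in\mathcal D_\ga$ we put $\si_j=2^{-j}\si$ and write
\[
(1-\Pi_\si)\psi=\sum_{j\ge0}(\Pi_{\si_{j+1}}-\Pi_{\si_j})\psi.
\]
The $j$-th term belongs to $\Pi_{\si_{j+1}}\hil$. So (a) gives
\begin{equation}\label{tail}
\sup_{\eps>0}\eps^{-\ga/2}\|Q(\eps)(1-\Pi_\si)\psi\|\les\sum_{j\ge0}\si_j^{-\ga/2}\|(1-\Pi_{\si_j})\psi\|.
\end{equation}
The right hand side tends to zero as $\si\to0$. Thus the limit $Z(\psi)$ exists, and Karamata's theorem completes the proof of (b).

To prove (c), we return to $\psi\in\Pi_\si\hil$ and take a unit vector $\xi\in\ker K$. By Proposition~\ref{dressed} and (\ref{mnu}), $\xi\in\Qf_1$ and $\lan\xi,N_t\xi\ran\les\int dk\,\nu_t|k|^{-2}\les t^{-2}$. In particular $\|\xi\|_t\les t^{-1/2}$. Since $K\xi=0$, equation (\ref{chi}) and Proposition~\ref{recoil} yield
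\[
\Big|\frac d{dt}\lan\xi,\chi_t\ran\Big|\les t^{-3/4}y(t)^{1/2}+t^{-5/4}\|\psi\|.
\]
By (\ref{energy}) and the Cauchy--Schwarz inequality, the integral of the right hand side over $[s,\infty)$ is at most $C\si^{1/4}\|\psi\|$. Hence $A\ge|\lan\xi,\chi_s\ran|-C\si^{1/4}\|\psi\|$.

Now let $f_\si=f\one_{\{|k|>\si\}}$. Then
\[
\Pi_\si\chi_s=\e^{-\|m_s(f-f_\si)\|^2/2}\,W(f_\si)\psi,
\]
and $\|m_s(f-f_\si)\|\les1$ by (\ref{mnu}). Using (\ref{softbound}) and (\ref{ZA}), we arrive at
\begin{equation}\label{lower}
Z(\psi)^{1/2}\ge C^{-1}\si^{-\ga/2}\Big(|\lan\xi,W(f_\si)\psi\ran|-C\si^{1/4}\|\psi\|\Big),\qquad\psi\in\Pi_\si\hil.
\end{equation}
For $\psi=W(f_\si)^*\Pi_\si\xi$ and small $\si$ the right hand side is positive. So $Z$ is a non-negative quadratic form which is non-zero on $\Pi_\si\hil$, and it is bounded there by (a). Its null space is a proper closed subspace.
\end{proof}

We single out two cases in which $Z$ can be shown to be positive on specific vectors. The first is the electron propagator in the Nelson model, where the spin factor can be dropped.

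\begin{corollary}\label{Nelson}
In the Nelson model, for every $\lambda\in\R$ and every regular $P$, there is $Z\in(0,\infty)$ such that
\[
\lan\Omega,\one_{[0,\eps]}(H(P)-E(P))\Omega\ran\sim Z\eps^{\ga_{\rm N}},\qquad
\lan\Omega,\e^{-tH(P)}\Omega\ran\sim Z\,\Gamma_{\rm E}(1+\ga_{\rm N})\,t^{-\ga_{\rm N}}\e^{-tE(P)}
\]
as $\eps\to0$ and $t\to\infty$, respectively.
\end{corollary}
\begin{proof}
We apply Theorem~\ref{main} with $c=0$, and have to show that $Z(\Omega)>0$. We use the positivity of the semigroup observed in \cite{Fr73}. After conjugation by the second quantization of a sign function, we may assume $g\le0$. The operator $H_0=H(P)-\phi(g)$ acts by multiplication, and $\|\phi(g)\e^{-tH_0}\|\le C(1+t^{-1/2})$. Hence the Dyson series of $\e^{-tH(P)}$ converges. Each of its terms preserves the cone of vectors with non-negative wave functions.

The vector $W(f_\si)^*\Pi_\si\xi$ used above has photons only in the set $\{g\ne0\}$, by Proposition~\ref{dressed}(a). Since $Z$ is continuous on $\Pi_\si\hil$, we can truncate this vector. We obtain $\psi$ with $Z(\psi)>0$, which has finitely many bounded wave functions, with all photon momenta in $\{|g|\ge\eta\}$ for some $\eta>0$. On this bounded set the $n$-photon wave function of $\e^{-H(P)}\Omega$ is bounded from below by a positive constant, as is seen from the term of order $n$ of the Dyson series. Thus $|\psi|\le C\e^{-H(P)}\Omega$ pointwise, and
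\[
\lan\psi,\e^{-tH(P)}\psi\ran\le C^2\lan\Omega,\e^{-(t+2)H(P)}\Omega\ran.
\]
By Theorem~\ref{main}(b), $Z(\psi)>0$ implies $Z(\Omega)>0$.
\end{proof}

The second case is a dressed electron $\xi'\in\ker K(P')$, of velocity $v'$, which receives the momentum $P-P'$. The corresponding operator $\e^{i(P-P')\cdot x}$, where $x$ is the position of the electron, maps the fiber $P'$ to the fiber $P$ and does not act on the field. The outgoing state is therefore the same vector $\xi'$, and its energy is measured by $H^{c_{v'}}(P)$. So $\|Q(\eps)\xi'\|^2$, with $c=c_{v'}$, is the probability that the energy exceeds that of a single electron of momentum $P$ by at most $\eps$. This distribution governs inclusive scattering on an external potential in the first Born approximation.

\begin{corollary}\label{kick}
Let $P'$ and $P$ be regular and let $c=c_{v'}$, so that in the Pauli--Fierz model $\ga$ is given by (\ref{BN}).
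\begin{enumerate}
\item[(a)] If $\ga<1$, then $\|Q(\eps)\xi'\|^2=\eps^\ga\big(Z(\xi')+o(1)\big)$ for every $\xi'\in\ker K(P')$.
\item[(b)] Let $P'$ be $L$-regular. For all $L$-regular $P$ in some neighbourhood of $P'$ we have $\ga<1$, and $Z$ does not vanish identically on $\ker K(P')$.
\end{enumerate}
\end{corollary}
\begin{proof}
If $\ga<1$, then $\xi'\in\mathcal D_\ga$ by (\ref{softbound}). This gives (a).

For (b), let $P_j\to P'$ be $L$-regular, and denote the associated objects by $f_j$, $\ga_j$, $Z_j$. It suffices to show that, along a subsequence, $Z_j(\xi')>0$ for some $\xi'\in\ker K(P')$. By Proposition~\ref{dressed}(b) we have $\sup_k|k|^{3/2}|f_j(k)|\to0$, so $\ga_j\to0$. We may also assume that unit vectors $\xi_j\in\ker K(P_j)$ converge to some $\xi'\in\ker K(P')$. For fixed $\si\le\si_0$, (\ref{lower}) and (\ref{softbound}) give
\[
\liminf_jZ_j(\Pi_\si\xi')^{1/2}\ge C^{-1}\big(1-C\si^{1/4}\big).
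\]
On the other hand, (\ref{tail}) and (\ref{softbound}) give $\limsup_jZ_j((1-\Pi_\si)\xi')^{1/2}\les\si^{1/2}$. Since $Z_j^{1/2}$ is a seminorm, the claim follows by choosing $\si$ small.
\end{proof}

Part (b) says that the constant $Z$ is positive after averaging over the states of the incoming electron. If $E$ is of class $C^2$ near $P'$, then all nearby momenta are $L$-regular with a common $L$.

\section{Conclusion and outlook}\label{Outlook}

We have shown that inclusive probabilities in two standard models of non-relativistic QED depend on the energy resolution exactly as predicted by the summation of infrared logarithms. The exponent is the classical one, evaluated at the renormalized velocity, for every strength of the coupling. We did not need asymptotic completeness, asymptotic fields or uniqueness of the dressed ground state.

Several questions remain open. At strong coupling we have not excluded a null set of momenta at which (\ref{curv}) fails. For a dressed incoming electron we needed $\ga<1$, because (\ref{softbound}) controls only one soft photon at a time. This restriction is mild for the physical value of $\alpha$, and we expect that bounds on multi-photon wave functions would remove it. Positivity of $Z$ on a prescribed vector was obtained only in the situations of Corollaries~\ref{Nelson} and \ref{kick}(b).

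Our result concerns the distribution function of the spectral measure. The corresponding statement about its density, which would give the decay of the propagator in real time, requires additional regularity. Finally, we treated a sudden momentum transfer. It would be interesting to prove (\ref{BN}) for a complete collision process, in terms of the coincidence arrangements of \cite{Dy12}.

\appendix

\section{Proof of Proposition~\ref{dressed}}\label{AppA}

We use the familiar combination of a photon mass, the pull-through formula and compactness, cf.\ \cite{Fr73,Ge00,GLL01,HS}. For small $\mu\ge0$ let $K_\mu=K+\mu N$ and let $e_\mu$ be the bottom of its spectrum. As $\Qf_1$ is a form core for $K$, we have $e_\mu\to0=e_0$ for $\mu\to0$. We call $\xi$ \emph{$\mu$-admissible} if it is a unit vector in the range of $\one_{[e_\mu,e_\mu+\mu^2]}(K_\mu)$. Such vectors exist for $\mu>0$. For $\mu=0$ they are the unit vectors of $\ker K$. We set
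\begin{align*}
A_k&=K_\mu-e_\mu-k\cdot D+\half k^2+\om(k)+\mu,\\
J_k&=F(k)\cdot(D-\half k)-\tau\cdot B(k).
\end{align*}

\medskip\noindent\textbf{Proof of Proposition~\ref{dressed}.}
Let $\mathsf E(\,\cdot\,)$ be the bottom of the spectrum of $H^{c_v}(\,\cdot\,)+\mu N$. By (\ref{shift}),
\[
A_k=H^{c_v}(P-k)+\mu N-\mathsf E(P)+|k|+\mu.
\]
Lemma~\ref{concave} applies to $\mathsf E$, and $\mathsf E(P)=E(P)+e_\mu$. So $A_k\ge(|k|+\mu)/(2L)$ for small $\mu$. By Lemma~\ref{normal} we have $k\cdot D\le\half K+Ck^2$, which gives $K_\mu\les A_k+e_\mu$ for $|k|\le\Lambda$.

Let $\xi$ be $\mu$-admissible. By Lemma~\ref{pull} below,
\begin{equation}\label{pt}
a(k)\xi=A_k^{-1}J_k\xi+A_k^{-1}a(k)(K_\mu-e_\mu)\xi.
\end{equation}
The last term vanishes for $\mu=0$. For $\mu>0$ its norm in $L^2(dk;\hil)$ is at most $C\mu^{-1}\mu^{-1/2}\mu^2=C\mu^{1/2}$, since $\mu N\le K_\mu$.

In the first term only $|k|\le\Lambda$ contributes. We use (\ref{Dlow}) with $\ka=|k|+\mu+e_\mu$. We have $\|(K+\ka)^{1/2}\xi\|\les\ka^{1/2}$ and $\|(K+\ka)^{1/2}A_k^{-1}\|\les\ka^{1/2}/(|k|+\mu)$. Consequently $\|A_k^{-1}D_i\xi\|\les\ka^{1/2}/(|k|+\mu)$. The other contributions to $J_k$ are $O(|k|^{1/2})$, so
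\begin{equation}\label{Jbound}
\|A_k^{-1}J_k\xi\|^2\les\frac{|k|+\mu+e_\mu}{|k|\,(|k|+\mu)^2}.
\end{equation}
For $\mu=0$, (\ref{pt}) and (\ref{Jbound}) give (\ref{softbound}) and the last assertion of part (a).

For $\mu>0$ we obtain $\lan\xi,N\xi\ran\les1+e_\mu\log(1/\mu)\les\log(1/\mu)$. Using $\xi$ as a trial vector for $K_{2\mu}$, we find $e_{2\mu}\le e_\mu+C\mu\log(1/\mu)$. Summation over the masses $2^{-j}\mu$ gives $e_\mu\les\mu\log(1/\mu)$. Thus $e_\mu\log(1/\mu)\to0$. By (\ref{Jbound}), $\lan\xi,N\xi\ran\les1$, and for every $r>0$
\begin{equation}\label{IR}
\int_{|k|\le r}dk\,\|a(k)\xi\|^2\les r+o(1)\qquad(\mu\to0).
\end{equation}

We claim that every sequence of $\mu_j$-admissible vectors $\xi_j$, with $\mu_j\to0$ and $\mu_j=0$ allowed, is relatively compact. On the shell $r\le|k|\le\Lambda$ we have $\|D_iA_k^{-1}\|\les1/r$ by (\ref{Dhigh}). So $k\mapsto A_k^{-1}$ is Lipschitz continuous there, uniformly in $j$. Replace it by a function which is constant on the cells $\Delta$ of a fine partition of the shell. Together with (\ref{pt}) and (\ref{IR}), this shows the following. For every $\eta>0$ and all large $j$, the vector $a(\,\cdot\,)\xi_j\in\mfh\otimes\hil$ lies within distance $\eta$ of $\mfh_\eta\otimes\hil$, where $\mfh_\eta$ is spanned by finitely many functions $\one_\Delta F_i$, $\one_\Delta\,k\cdot F$ and $\one_\Delta B_i$. If $\pi$ is the projection onto $\mfh_\eta$, this means that $\lan\xi_j,\dG(1-\pi)\xi_j\ran\le\eta^2$. The projection $\Gamma(\pi)\one_{[0,n]}(N)$ has finite rank, and
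\[
1-\Gamma(\pi)\one_{[0,n]}(N)\le\dG(1-\pi)+N/n.
\]
The claim follows.

Taking $\mu_j>0$, we obtain a limit point $\xi$ of norm one. By lower semicontinuity, $\lan\xi,K\xi\ran\le\lim(e_{\mu_j}+\mu_j^2)=0$, so $\ker K\ne\{0\}$. Taking $\mu_j=0$, we see that the unit sphere of $\ker K$ is compact. This proves (a).

In the situation of (b), every limit point of $\nabla E(P_j)$ satisfies (\ref{curv}) at $P$ and thus equals $v$. Hence the functions $F$ belonging to $P_j$ converge uniformly on every shell, and $K(P_j)\to K(P)$ as bounded forms on $\Qf$. All the estimates above are uniform in $j$ for $\mu=0$, so $(\xi_j)$ is relatively compact. It is bounded in $\Qf$, which implies $\lan\xi_j,K(P)\xi_j\ran\to0$. Its limit points therefore lie in $\ker K(P)$. \qed

\medskip
The following lemma justifies (\ref{pt}) at the level of forms.

\begin{lemma}\label{pull}
If $\xi$ is $\mu$-admissible, then for almost all $k$ the vector $a(k)\xi$ belongs to the form domain of $K_\mu$, and $A_ka(k)\xi=J_k\xi+a(k)(K_\mu-e_\mu)\xi$.
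\end{lemma}
\begin{proof}
Let $r>0$, $N^r=\dG(\one_{\{|k|>r\}})\le\Hp/r$ and $\Theta=(1+\min(N^r,n))^{1/2}$. The commutators $[D_i,\Theta]$ and $[\phi(B_i),\Theta]$ involve only creation and annihilation operators of photons with $|k|>r$. They are bounded uniformly in $n$, because $\sqrt l\,(\sqrt{l+1}-\sqrt l)\le\half$. Commuting one factor $\Theta$ through the form $\lan\Theta^2\xi,K_\mu\xi\ran$, we get
\[
\lan\Theta\xi,K_\mu\Theta\xi\ran\le\|\Theta\xi\|\,\|\Theta K_\mu\xi\|+C\|D\Theta\xi\|+C\|\Theta\xi\|\,(1+\|D\xi\|).
\]
Both $\xi$ and $K_\mu\xi$ lie in $\Qf$, so $\|\Theta\xi\|$ and $\|\Theta K_\mu\xi\|$ are bounded in $n$. By (\ref{Dhigh}) the left hand side is bounded in $n$ as well. Thus $(1+N^r)^{1/2}\xi$ is in the form domain of $K_\mu$. It follows that $k\mapsto a(k)\xi$ is locally square integrable on $\{|k|>r\}$ with values in this form domain.

The commutation relations $a(k)D=(D-k)a(k)-F(k)$, $[a(k),\dG(\om+\mu)]=(\om(k)+\mu)a(k)$ and $[a(k),\phi(B)]=B(k)$ now give the identity, tested against vectors with finitely many photons of bounded momenta. A countable family of such vectors is a form core, which completes the proof.
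\end{proof}

\section{Proof of Proposition~\ref{recoil}}\label{AppB}

We call a complex function $h$ \emph{soft} if $|h|\les|k|^{-1/2}u/m$. Since $1-m\le u$, the form factors in $\delta_t$ are soft, and those in $\beta_t$ are $|k|$ times soft functions. By (\ref{mnu}) we have $u^2/m^2\le u/(t\om)$, and by definition $u^2/(m^2\nu)=2u/\om$. For soft $h$ and $j=0,1$ this gives
\[
\||k|^jh\|\les t^{-1-j},\qquad\||k|^j\nu^{-1/2}h\|\les t^{-1/2-j},\qquad\int dk\,(|F|+|B|)|h|\les t^{-2}.
\]
We combine these bounds with (\ref{standard}) and with $\|\xi\|\le t^{1/2}\|\xi\|_t$. With $a^\#$ standing for $a$ or $a^*$, we obtain
\begin{equation}\label{soft}
\|a^\#(|k|^jh)\xi\|\les t^{-1/2-j}\|\xi\|_t.
\end{equation}
The commutator $[D_i,\phi(h)]$ equals $a(k_ih)-a^*(k_ih)$ plus a constant of order $t^{-2}$. Using also $\nu\le1/(2t)$, we get
\begin{equation}\label{comm}
\|[X,\phi(h)]\xi\|\les t^{-3/2}\|\xi\|_t\qquad\text{for }X=D_i,\ \dG(\om+\nu),\ \phi(B_i).
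\end{equation}

\medskip\noindent\textbf{Proof of Proposition~\ref{recoil}.}
The constants in $\delta_t$ and $\beta_t$ are $O(t^{-1})$ and $O(t^{-2})$, respectively. So by (\ref{soft}) the last two terms in (\ref{R}) are bounded by $Ct^{-1}\|\xi\|_t\|\chi\|_t$. By (\ref{Dlow}) with $\ka=1/t$, the constant in $\delta_t$ contributes at most $Ct^{-1/2}\|\xi\|_t\|\chi\|_t$ to the first two terms. Since $a^\#(h)$ is a linear combination of $\phi(h)$ and $\phi(ih)$, it remains to show that
\begin{equation}\label{key}
|\lan D_i\xi,\phi\chi\ran|\les t^{-1/4}\|\xi\|_t\|\chi\|_t,\qquad\phi=\phi(h),\quad h\text{ soft}.
\end{equation}

Let $S=K+N_t+t^{-1}$ and $\ka=t^{-1/2}$. We call a vector \emph{low} if it lies in the range of $\one_{[0,\ka]}(S)$, and \emph{high} if it is orthogonal to this range. The decomposition into low and high parts is orthogonal for $\|\cdot\|_t$. So it suffices to consider three cases.

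If $\xi$ is high, then $\|D_i\xi\|\les\ka^{-1/2}\|\xi\|_t$ by (\ref{Dhigh}). Together with (\ref{soft}) this gives (\ref{key}), since $\ka^{-1/2}t^{-1/2}=t^{-1/4}$.

If $\chi$ is high, we write
\[
\lan D_i\xi,\phi\chi\ran=\lan\phi\xi,D_i\chi\ran+\lan\xi,[D_i,\phi]\chi\ran.
\]
The first term is estimated as in the previous case. The second is at most $Ct^{-1}\|\xi\|_t\|\chi\|_t$ by (\ref{comm}).

If both vectors are low, we apply (\ref{Dlow}) and Lemma~\ref{lowlemma} below. As $\|(K+\ka)^{1/2}\xi\|\les(\ka t)^{1/2}\|\xi\|_t$, we get
\[
|\lan\xi,D_i\phi\chi\ran|\les\ka^{-1/2}\cdot(\ka t)^{1/2}\|\xi\|_t\cdot\ka^{1/2}t^{-1/2}\|\chi\|_t=t^{-1/4}\|\xi\|_t\|\chi\|_t.
\]
This proves (\ref{key}). \qed

\medskip
It remains to show that a soft field does not raise the energy of a low vector by much.

\begin{lemma}\label{lowlemma}
If $\chi$ is low, then $\phi\chi\in\Qf_1$ and $\|(S+\ka)^{1/2}\phi\chi\|\les\ka^{1/2}t^{-1/2}\|\chi\|_t$.
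\end{lemma}
\begin{proof}
Put $T=S+\ka$. The group $U_x=\e^{ix\phi}$ acts strongly continuously on $\Qf_1$. As bounded forms on $\Qf_1$ we have $U_x^*TU_x=T+ix[T,\phi]+O(x^2)$, where by (\ref{K})
\[
\lan\zeta,[T,\phi]\chi\ran=\half\lan D\zeta,[D,\phi]\chi\ran-\half\lan[D,\phi]\zeta,D\chi\ran+\lan\zeta,[\dG(\om+\nu)+\tau\cdot\phi(B),\phi]\chi\ran.
\]
Let $\zeta\in D(T)$. Then
\[
\lan T\zeta,U_x\chi\ran=\lan U_{-x}\zeta,T\chi\ran+ix\lan U_{-x}\zeta,[T,\phi]\chi\ran+O(x^2).
\]
We differentiate at $x=0$. Since $T\chi$ is low, it belongs to $D(\phi)$, and we obtain
\begin{equation}\label{weak}
\lan T\zeta,\phi\chi\ran=\lan\zeta,\phi T\chi\ran+\lan\zeta,[T,\phi]\chi\ran.
\end{equation}

We have $\|\zeta\|+\|D\zeta\|\les\ka^{-1/2}\|T^{1/2}\zeta\|$, $\|\zeta\|_t\le\|T^{1/2}\zeta\|$, $\|D\chi\|\les t^{1/2}\|\chi\|_t$ and $\|T\chi\|_t\le2\ka\|\chi\|_t$. By (\ref{soft}) and (\ref{comm}), the modulus of (\ref{weak}) is therefore at most
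\[
C\big(\ka^{1/2}t^{-1/2}+\ka^{-1/2}t^{-3/2}+t^{-1}\big)\|T^{1/2}\zeta\|\,\|\chi\|_t.
\]
As $\ka\ge1/t$, the first term in the bracket dominates. Since $D(T)$ is a core for $T^{1/2}$, the lemma follows by duality.
\end{proof}

\section{Proof of Proposition~\ref{evolution}}\label{AppC}

We use a theorem of Lions \cite[Chapter 3]{LM}. Let $\mathcal V$ be a separable Hilbert space, densely and continuously embedded in $\hil$. Let $\mathcal L_t$, with $t$ in a compact interval, be a measurable family of uniformly bounded forms on $\mathcal V$ such that $\mathrm{Re}\lan\chi,\mathcal L_t\chi\ran+C\|\chi\|^2\ge C^{-1}\|\chi\|_{\mathcal V}^2$. Then for every initial value in $\hil$ the equation $\partial_t\chi=-\mathcal L_t\chi$ has a unique solution in $L^2(\mathcal V)\cap H^1(\mathcal V^*)$. This solution is continuous in $\hil$, and $\partial_t\|\chi\|^2=-2\,\mathrm{Re}\lan\chi,\mathcal L_t\chi\ran$.

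\medskip\noindent\textbf{Proof of Proposition~\ref{evolution}.}
By Proposition~\ref{recoil} and the choice of $\si_0$, the theorem applies to $\mathcal V=\Qf_1$ and $\mathcal L_t=K+N_t+R_t$. It remains to prove (\ref{factor}).

Let $\mathcal E$ be the span of the vectors $w\otimes e(z)$, where $w\in\mathbb C^2$, $z\in\mfh$ has bounded support, and $e(z)=\e^{a^*(z)}\Omega$. This space is dense in $\Qf$ and in $\Qf_1$. The operators $Y_t$ and $Y_t^*$ preserve $\mathcal E$ and are bounded on $\Qf_1$, locally uniformly in $t$. For $\eta\in\mathcal E$, the function $t\mapsto Y_t^*\eta\in\Qf_1$ is continuously differentiable. We have
\begin{equation}\label{symbol}
\lan e(z'),Y_te(z)\ran=\exp\int dk\,\Big(-\half m^2f^2+mfz+\bar z'(mz-m^2f)\Big).
\end{equation}
Thus $Y_te(z)$ is proportional to $e(mz-m^2f)$, and $Y_t^*e(z')$ is proportional to $e(mz'+mf)$. Between vectors from $\mathcal E$ this gives the relations
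\[
(a+f)Y_t=Y_t(ma+uf),\qquad(a^*+f)Y_t=Y_t\,m^{-1}a^*.
\]

Let $X^f$ denote the result of the substitution $a\to a+f$ in the normal ordered expression $X$. The above relations yield
\begin{gather*}
D^fY_t=Y_t(D-\delta_t),\qquad\phi(B)^fY_t=Y_t(\phi(B)+\beta_t),\\
\dG(\om)^fY_t=Y_t\big(\dG(\om)+a^*(\om uf/m)\big).
\end{gather*}
All the form factors occurring here are square integrable, by (\ref{mnu}). Taking the adjoint of the first identity, we also have $Y_t^*D^f\eta=(D-\delta_t^*)Y_t^*\eta$ for $\eta\in\mathcal E$. Since $\hat H=K^f$, we conclude from (\ref{K}) and (\ref{R}) that
\begin{equation}\label{first}
\lan\eta,\hat HY_t\chi\ran=\lan Y_t^*\eta,\big(K+R_t+a^*(\om uf/m)\big)\chi\ran
\end{equation}
for $\eta,\chi\in\mathcal E$. Next, we differentiate (\ref{symbol}) using $\partial_tm=\nu m$, and get
\begin{equation}\label{second}
\lan\partial_tY_t^*\eta,\chi\ran=\lan Y_t^*\eta,\big(N_t-2a^*(\nu mf)+r_t\big)\chi\ran,\qquad r_t=\int dk\,\nu m^2f^2.
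\end{equation}

The efficiency $u_t$ was chosen so that $2\nu m=\om u/m$. Hence the creation operators in (\ref{first}) and (\ref{second}) cancel. Also $r_t=\half\int dk\,\om uf^2=-\partial_t\vartheta_t/\vartheta_t$. Adding the two identities, we obtain
\[
\lan Y_t^*\eta,\mathcal L_t\chi\ran=\lan\eta,(\hat H-r_t)Y_t\chi\ran+\lan\partial_tY_t^*\eta,\chi\ran.
\]
By continuity this extends to all $\chi\in\Qf_1$.

Now let $\chi_t$ solve (\ref{chi}) and set $\psi_t=\vartheta_tY_t\chi_t$. This function is locally square integrable with values in $\Qf$. By the last identity, $\partial_t\lan\eta,\psi_t\ran=-\lan\eta,\hat H\psi_t\ran$ for $\eta\in\mathcal E$, and by density for all $\eta\in\Qf$. Finally $\psi_s=\Gamma(m_s)\psi=\psi$, because $m_s=1$ for $|k|>\si$ and $\psi\in\Pi_\si\hil$. The uniqueness part of Lions' theorem, with $\mathcal V=\Qf$, gives $\psi_t=\e^{-(t-s)\hat H}\psi$. \qed

\end{document}
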